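\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bO}{\mathbb O}
\newcommand{\K}{\mathbb K}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\mc}{\mathcal}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Pinching below $1/4$ in all dimensions]
{Projective Spaces and Pinching Below $1/4$ with a Constant Independent of the Dimension}
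\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Berger's pinching-below-$1/4$ theorem holds with a constant that
does not depend on the dimension: there is $\delta<1/4$ such that every closed,
simply connected, $\delta$-pinched manifold is homeomorphic to a sphere or
diffeomorphic to $\bC P^m$, $\bH P^m$ or $\bO P^2$. In the projective case, a
fiberwise $\delta$-pinched metric on a smooth bundle reduces its structure group
to the isometry group of the symmetric metric.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction and statement of results}

A Riemannian manifold is \emph{$\delta$-pinched} if, after scaling, its sectional
curvatures lie in $[1,1/\delta]$. A \emph{projective space} will mean $\bC P^m$ or
$\bH P^m$ with $m\geq2$, or $\bO P^2$, carrying the symmetric metric with
$1\leq\sec\leq4$.

Berger \cite{B83} proved in 1983 that for each even $n$ there is $\delta_n<1/4$ such
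that every closed, simply connected, $\delta_n$-pinched $n$-manifold is homeomorphic
to a sphere or diffeomorphic to a projective space. Abresch and Meyer
\cite{AM96,AM97} found one constant below $1/4$ that gives a topological sphere in all
odd dimensions. In even dimensions their uniform result determines only cohomology
rings. This left open whether $\delta_n$ can be taken independent of $n$. We show
that it can, for single manifolds and for families.

\begin{main}
There is a constant $\ve>0$ with the following properties. Let $M$ be a closed, simply
connected manifold, of any dimension, that is not homeomorphic to a sphere and that
has a metric with $1\leq\sec\leq4+\ve$.
\begin{enumerate}
\item[(i)] $M$ is diffeomorphic to a projective space $P$.
\item[(ii)] If a smooth $M$-bundle over a paracompact Hausdorff space has a fiberwise
metric with $1\leq\sec\leq4+\ve$, then it is equivalent to a $P$-bundle with structure
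group $\Isom(P)$.
\end{enumerate}
\end{main}

The diffeomorphism in (i) can be chosen with bi-Lipschitz constant tending to $1$ as
$\ve\to0$, uniformly in the dimension; see Theorem~\ref{Exist}.

\begin{remark}
Petersen and Tao \cite{PT}, building on Brendle and Schoen \cite{BS}, obtain a
diffeomorphism in the spherical case as well, for a constant that depends on $n$.
We do not make that case uniform: as in \cite{B83,AM96}, our spherical alternative is
topological. Our $\ve$ comes from a limiting argument and is not explicit.
\end{remark}

Part (ii) is modeled on the theorem of Farrell, Gang, Knopf and Ontaneda \cite{FGKO}, who
linearize sphere bundles with strictly $1/4$-pinched fiberwise metrics. (See
\cite{CGGK} for real projective fibers.) They let a diffusion, Ricci flow, carry every
fiber to the model, and then patch the resulting identifications. The diffusion runs
for a long time and may drift along the diffeomorphism group. They control the drift
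by splitting off the finitely many modes that do not decay and solving for the
unstable ones backwards in time.

Drift is also the obstacle here, because the amount of smoothing needed grows with the
dimension. Ricci flow is not suitable, since $\bC P^m$ is dynamically unstable
\cite{Kr}. We use instead the diffusion that averages over geodesics of length almost
$\pi/2$. There are two steps. We first compare $M$ with a projective space up to small
additive errors. We then split off the finitely many slow modes of the diffusion. On
these it can be run backwards, and this gives derivative bounds that do not involve
the dimension. The slow modes produce the diffeomorphism.

\begin{remark}
Part (ii) is a real restriction. The orientation-preserving mapping class group of
$\bC P^3$ is $\mathbb Z/4$ \cite{Bru}, while its orientation-preserving isometry group
is connected. So the mapping tori of the nontrivial classes have no fiberwise metric
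with $1\leq\sec\leq4+\ve$.
\end{remark}

\part{Topology}

\section{Notations and definitions}

The letter $C$ and the symbol $O(\cdot)$ refer to universal constants. In particular,
they never depend on the dimension. We write $\|\cdot\|$ for operator norms and
$R(a,b,c,d)=\ip{R(a,b)c}{d}$, with $R(a,b,b,a)=\sec(a,b)$ for orthonormal $a,b$.
Parallel transport is denoted by $\tau$. If $x$ and $y$ are joined by a unique
shortest segment, then $\tau_{xy}$ is transport along it and $\log_xy$ is its initial
vector, of length $d(x,y)$.

A \emph{smooth $M$-bundle} has structure group $\Diff(M)$, with the $C^\infty$
topology. A \emph{fiberwise metric} is a choice of Riemannian metrics on the fibers
that is continuous in the $C^\infty$ topology in each bundle chart.

Let $\mc M(\ve)$ be the class of closed, simply connected Riemannian manifolds with
$1\leq\sec\leq4+\ve$ that are not homeomorphic to spheres. We always take
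$\ve\leq10^{-6}$. Then every $M\in\mc M(\ve)$ has even dimension \cite{AM96}.
Klingenberg's estimate and the diameter sphere theorem \cite{GS} give
\begin{equation}\label{inj}
\pi/\sqrt{4+\ve}\leq\inj M\leq\diam M\leq\pi/2 .
\end{equation}

Let $P$ be a projective space and $G=\Isom(P)$. Sending a line to the orthogonal
projection onto it embeds $P$ in a space $\mc H$ of Hermitian matrices. We scale the
Hilbert--Schmidt norm so that this embedding is Riemannian, and we regard $P$ as a
subset of $\mc H$. The group $G$ acts orthogonally on $\mc H$. We need two facts.
\begin{itemize}
\item[(P1)] The nearest point projection $\Pi$ onto $P$ is defined and
$G$-equivariant on a neighborhood of universal radius, and its first two derivatives
there are at most $C$.
\item[(P2)] For $g\in G$ acting on $\mc H$, one has $\|g-1\|\leq C\max_xd(gx,x)$. If
$\|g-1\|$ is below a universal constant, then $\log g$ lies in the Lie algebra of $G$.
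\end{itemize}
Both are clear for the single space $\bO P^2$. For $\K P^m$, the map $\Pi$ is the
spectral projection for the top eigenvalue, so (P1) follows from the resolvent formula.
It holds for $\R P^m$ too. An isometry of $\K P^m$ with small displacement $\rho$ is
homotopic to the identity, so it is conjugation by a unitary matrix $U$. Diagonalize
$U$ and test it on the points $[e_a+e_b]$, and also on $[e_a+e_b\mathbf j]$ if
$\K=\bH$. This shows that $\|U-1\|\leq C\rho$ after multiplication by a central scalar,
and (P2) follows.

\section{Almost parallel diffeomorphisms onto projective spaces}

Let $0<\eta\leq1/4$. An \emph{$\eta$-model} of $M\in\mc M(\ve)$ is a diffeomorphism
$\psi$ from $M$ onto a projective space such that
\[
\|d\psi^{\pm1}\|\leq1+\eta,\qquad
\|d\psi_y\,\tau_{xy}-\tau_{\psi x\,\psi y}\,d\psi_x\|\leq\eta
\quad\text{whenever } d(x,y)\leq1 .
\]
The Main Theorem rests on the existence and approximate uniqueness of such maps.

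\begin{theorem}\label{Exist}
For every $\eta\in(0,1/4]$ there is $\ve>0$ such that every $M\in\mc M(\ve)$ has an
$\eta$-model.
\end{theorem}

For a map $f:M\to\mc H$, put $|f|_{C^1}=\sup(|f|+\|df\|)$.

\begin{lemma}\label{Unique}
For every $\rho>0$ there is $\eta>0$, independent of the dimension, such that any two
$\eta$-models $\psi,\psi':M\to P$ satisfy $|g\psi'-\psi|_{C^1}<\rho$ for some $g\in G$.
\end{lemma}

Both statements are proved in Part~\ref{Analysis}.

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Main Theorem]
Fix a small universal $\rho>0$. Take $\eta$ from Lemma~\ref{Unique}, and take $\ve$
from Theorem~\ref{Exist} applied to $\eta/2$. Part (i) is then immediate. The space $P$
is determined by the cohomology of $M$.

Let $E\to B$ be a bundle as in (ii). An $\eta/2$-model of one fiber extends, through a
bundle chart, to $\eta$-models of the nearby fibers. So there is a locally finite open
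cover $\{U_\alpha\}$ of $B$ with bundle charts consisting of $\eta$-models
$\psi_\alpha(b):E_b\to P$.

After refining the cover, we may assume that for each nonempty $U_\alpha\cap U_\beta$
there is a single $g_{\alpha\beta}\in G$ with
\begin{equation}\label{near}
|g_{\alpha\beta}\psi_\beta(b)-\psi_\alpha(b)|_{C^1}<\rho
\qquad\text{for all } b\in U_\alpha\cap U_\beta .
\end{equation}
To see this, choose closed sets $B_\alpha\subset U_\alpha$ whose interiors cover $B$.
At each $b$, apply Lemma~\ref{Unique} to the finitely many pairs $\alpha,\beta$ with
$b\in B_\alpha\cap B_\beta$. Choose a neighborhood of $b$ on which these isometries
still work, which lies in one $B_\alpha$, and which misses every $B_\beta$ not
containing $b$. These neighborhoods form the refinement.

Let $\{\lambda_\alpha\}$ be a locally finite partition of unity subordinate to the
cover. By \eqref{near} and (P2), the defect
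$\kappa=\sup\|g_{\alpha\beta}g_{\beta\gamma}-g_{\alpha\gamma}\|$, taken over triple
intersections, is at most $C\rho$. We remove it by the averaging iteration of Grove,
Karcher and Ruh \cite{GKR}. Define $G$-valued functions on $U_\alpha\cap U_\beta$ by
\[
g'_{\alpha\beta}
=\exp\Big(\sum_\gamma\lambda_\gamma
\log\big(g_{\alpha\gamma}g_{\beta\gamma}^{-1}g_{\alpha\beta}^{-1}\big)\Big)g_{\alpha\beta}
=\sum_\gamma\lambda_\gamma\,g_{\alpha\gamma}g_{\beta\gamma}^{-1}+O(\kappa^2).
\]
The terms of the last sum lie within $\kappa$ of $g_{\alpha\beta}$. Hence a product of
two such averages differs from the average of the products by $O(\kappa^2)$. So $g'$
has defect $O(\kappa^2)$, and $\|g'-g\|=O(\kappa)$. The iteration therefore converges
uniformly to a continuous $G$-valued cocycle $h_{\alpha\beta}$ with
$\|h_{\alpha\beta}-g_{\alpha\beta}\|\leq C\rho$.

For $b\in U_\alpha$, put
\[
\chi_\alpha(b)=\Pi\circ\sum_\beta\lambda_\beta(b)\,h_{\alpha\beta}(b)\,\psi_\beta(b)
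\;:\;E_b\longrightarrow P .
\]
By \eqref{near} and (P1), $|\chi_\alpha(b)-\psi_\alpha(b)|_{C^1}\leq C\rho$. Thus
$\chi_\alpha(b)$ is a local diffeomorphism, and it is a diffeomorphism because $P$ is
simply connected. It depends continuously on $b$ in the $C^\infty$ topology. The
cocycle identity and the equivariance of $\Pi$ give
$\chi_\alpha=h_{\alpha\beta}\chi_\beta$. So the $\chi_\alpha$ form an atlas with
transition functions in $G$.
\end{proof}

\begin{remark}
The same formulas linearize a finite group $\Gamma$ of isometries of $M$. Use $\Gamma$
as index set, with equal weights, with $\psi_\alpha=\psi\circ\alpha^{-1}$, and with
$g_{\alpha\beta}$ depending only on $\alpha^{-1}\beta$. Then $h$ comes from a
homomorphism $\Gamma\to G$, and $\chi_1$ is equivariant. Hence a closed manifold with
$1\leq\sec\leq4+\ve$ whose universal cover is not a topological sphere is diffeomorphic
to a locally symmetric space.
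\end{remark}

\part{Analysis}\label{Analysis}

\section{Outline of the argument}\label{Outline}

Fix $\eta$, and consider any sequence $M_i\in\mc M(\ve_i)$ with $\ve_i\to0$. To prove
Theorem~\ref{Exist}, it suffices to show that some $M_i$ has an $\eta$-model. We may
assume that $n_i=\dim M_i$ is constant or tends to infinity. Fix a nonprincipal
ultrafilter. Limits, and the phrase ``for large $i$'', refer to it. The symbol $o(1)$
denotes a quantity that tends to zero uniformly over all points and unit vectors
involved.

\subsection{The first step}
By a \emph{limit space} we mean the ultralimit $X$ of a sequence of closed manifolds
with
\[
1\leq\sec\leq4+o(1),\qquad \pi/2-o(1)\leq\inj\leq\diam\leq\pi/2 .
\]
Its points are sequences of points, modulo sequences at distance $o(1)$. By
\eqref{inj}, the $M_i$ define a limit space. So does any sequence of projective spaces,
including real ones.

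Polarization gives $|R(a,b)c|\leq C|a||b||c|$ on these manifolds. So exponential maps
and parallel transport over bounded distances obey universal Lipschitz bounds, and they
pass to the limit. At $x=(x_i)$ we obtain a Hilbert space $T_x$, the ultraproduct of
the tangent spaces at the $x_i$, and a map $\exp_x:T_x\to X$. Different representatives
of $x$ are identified by transport along short segments.

A closed manifold with $\sec\leq\Lambda$ and $\inj\geq\pi/\sqrt\Lambda$ is
$\mathrm{CAT}(\Lambda)$, so $X$ is $\mathrm{CAT}(4)$; see \cite[II.4.16, II.3.10]{BH}.
Let $u,v\in T_x$ be unit vectors, let $a,b\in[0,\pi/2]$, and put
$d=d(\exp_xau,\exp_xbv)$. Toponogov's theorem and the $\mathrm{CAT}$ inequality give
\begin{align}
\cos d&\geq\cos a\cos b+\sin a\sin b\,\ip uv,\label{T}\\
\cos 2d&\leq\cos 2a\cos 2b+\sin 2a\sin 2b\,\ip uv.\label{CAT}
\end{align}
The segments issuing from $x$ are exactly the curves $\gamma_v(t)=\exp_xtv$ with
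$t\leq\pi/2$. Those shorter than $\pi/2$ are determined by their endpoints. The metric
angle between $\gamma_u$ and $\gamma_v$ is $\angle(u,v)$.

\begin{lemma}\label{Transport}
A distance-preserving map $f$ between limit spaces satisfies
$f\circ\exp_x=\exp_{fx}\circ f_*$ on vectors of length at most $\pi/2$, where the maps
$f_*$ are linear, isometric, and commute with parallel transport along segments.
\end{lemma}

\begin{proof}
The map $f$ preserves segments and angles, which defines $f_*$. Since $f_*$ preserves
inner products, it is linear. In the approximating manifolds, let $|v|,|w|\leq t\leq1/2$
and $y=\exp_xv$. The curve
$\lambda\mapsto\exp_{\exp\lambda v}\tau((1-\lambda)v+w)$ joins $\exp_x(v+w)$ to
$\exp_y\tau w$. Its velocity is $Y(1)$, where $Y$ is a Jacobi field along a geodesic of
speed at most $2t$ with $Y'(0)=-Y(0)$ and $|Y(0)|\leq t$. Hence
\[
d(\exp_x(v+w),\exp_y\tau w)\leq Ct^3 .
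\]
This passes to both limit spaces. So $\|f_*\tau-\tau f_*\|\leq Ct^2$ along segments of
length $t$. Subdivide a given segment and let $t\to0$.
\end{proof}

The next lemma extends Berger's rigidity theorem to limits that may have infinite
dimension. We write $\pr_V$ for orthogonal projection onto $V$.

\begin{lemma}\label{Limit}
Let $X$ be the limit of $M_i\in\mc M(\ve_i)$, and let $p\in X$. Either $X$ is isometric
to $\bO P^2$, or $T_p$ is a Hilbert space of dimension at least $2$ over
$\K\in\{\R,\bC,\bH\}$ and, in the notation of \eqref{T} with $V(v)=v\K$,
\begin{equation}\label{dist}
\cos^2d=\cos^2a\cos^2b+2\cos a\cos b\sin a\sin b\,\ip uv
+\sin^2a\sin^2b\,|\pr_{V(v)}u|^2 .
\end{equation}
The metric determines the scalar multiplication up to an automorphism of $\K$.
\end{lemma}

The proof is in Section~\ref{sec:Limit}. Formula \eqref{dist} is the law of cosines of
$\K P^m$. When $n_i$ is constant, this is all we need. When $n_i\to\infty$, we transfer
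it back to $M=M_i$ as follows. From now on we usually omit the index $i$.

\begin{lemma}\label{Coarse}
Suppose $n\to\infty$. Then $\K\neq\R$, and for large $i$ there are a smooth map
$\vp:M\to P=\K P^m$ with $\|d\vp\|\leq C$ and a measurable field of linear isometric
isomorphisms $D_x:T_xM\to T_{\vp x}P$ with the following property. For each fixed
$r<\pi/2$ and all $x,y$ with $d(x,y)\leq r$,
\begin{equation}\label{coarse}
|D_x\log_xy-\log_{\vp x}\vp y|+\|D_y\tau_{xy}-\tau_{\vp x\,\vp y}D_x\|=o(1).
\end{equation}
\end{lemma}

The proof is in Section~\ref{sec:Coarse}. The lemma does not say that $d\vp$ is close
to $D$, or that $D$ is continuous.

\subsection{The second step}
To improve $\vp$, we need to know that most geodesics through \emph{every} point have
the Jacobi fields of the model. Below, $dv$ is the invariant probability measure on the
unit sphere of $T_xM$.

\begin{lemma}\label{Jacobi}
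Suppose $n\to\infty$. For a unit vector $e\in T_xM$, let $E$ be the parallel field and
$Z$ the Jacobi field along $\gamma_v$ with $E(0)=Z(0)=e$ and $Z'(0)=0$. Then, uniformly
in $x$, $e$ and $t\in[0,\pi/2]$,
\[
\int\big(|Z(t)-\cos t\,E(t)|+|Z'(t)+\sin t\,E(t)|\big)\,dv=o(1).
\]
\end{lemma}

The proof is in Section~\ref{sec:Jacobi}. For $t$ near $\pi/2$, the lemma says that
moving $x$ hardly moves the far end of a typical geodesic, and turns its direction
there. So averaging over these geodesics contracts Lipschitz constants strongly, as in
Ollivier's coarse Ricci curvature \cite{Ol}. Moreover, the directions at the far ends
record the position of $x$. The next section uses both facts.

\section{Slow modes of the averaging operator}\label{sec:Average}

Throughout this section $n\to\infty$. Fix a small $\beta>0$. The terms $o(1)$ may depend
on $\beta$, but the constants $C$ do not. Choose a smooth probability density for $t$
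supported in $[\pi/2-2\beta,\pi/2-\beta]$, and let $\mu$ be its product with $dv$. We
normalize the volume measure of $M$ to have total mass $1$.

Consider a Euclidean vector bundle over $M$ with a metric connection whose curvature is
at most $C$. For a section $s$, define
\[
(As)(x)=\int\tau^{-1}s(\gamma_v(t))\,d\mu(t,v).
\]
For large $i$, the support of $\mu$ lies within the injectivity radius, so $A$ has a
smooth kernel. The geodesic flow preserves Liouville measure, so $A$ is self-adjoint on
$L^2$, of norm at most $1$.

Put $\Lip s=\sup_{|e|=1}|\nabla_es|$. To differentiate $As$ in the direction $e$, move
$v$ by parallel transport. The variation field of $\gamma_v$ is then $Z$.
Lemma~\ref{Jacobi} gives $\int|Z|\,d\mu\leq3\beta$ for large $i$, and the variation of
$\tau$ is an integral of curvature. Hence
\begin{equation}\label{A1}
\Lip As\leq3\beta\Lip s+C\|s\|_\infty .
\end{equation}
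For a function $f$ the last term is absent, and $Af$ has the same mean as $f$. Since
$\diam M\leq2$,
\begin{equation}\label{A2}
Af\leq\int_Mf+6\beta\Lip f .
\end{equation}

Let $\mc S$ be the sum of the eigenspaces of $A$ with eigenvalue at least $1/2$. It is a
finite-dimensional space of smooth sections. Its elements are the \emph{slow modes}.

\begin{lemma}\label{Slow}
If $\beta$ is below a universal constant, then $\|s\|_\infty+\Lip s\leq C\|s\|_2$ for all
$s\in\mc S$.
\end{lemma}

\begin{proof}
Let $N_0$ and $N_1$ be the maxima of $\|s\|_\infty$ and $\Lip s$ on the $L^2$ unit ball
of $\mc S$. Each $s$ in this ball is $As'$ for some $s'\in\mc S$ with $\|s'\|_2\leq2$.
Since $|s|\leq A|s'|$, estimates \eqref{A2} and \eqref{A1} give
\[
N_0\leq2+12\beta N_1,\qquad N_1\leq6\beta N_1+2CN_0 .
\]
For small $\beta$, these bound $N_0$ and $N_1$.
\end{proof}

Let $L\subset M\times\K^{m+1}$ be the pullback under $\vp$ of the tautological line
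bundle, with its natural connection. We apply the above to $\Hom_\R(L,TM)$. Its
curvature is at most $C$ because $\|d\vp\|\leq C$. Since $L$ has real rank at most $4$,
its Euclidean and operator norms differ by a factor of at most $2$.

Identify $T_{\vp x}P$ with $\Hom_\K(L_x,L_x^\perp)$, and use the real inner product on
$\K^{m+1}$. For $z\in\K^{m+1}$, define a measurable section $\sigma_z$ by
\[
\ip{\sigma_z(x)u}{e}=\ip{z}{(D_xe)u},\qquad u\in L_x,\ e\in T_xM .
\]
Let $s_z$ be the $L^2$ projection of $\sigma_z$ to $\mc S$. It is real-linear in $z$.

Take $z,u,e,v$ of unit length, and write $\hat e=(D_xe)u$ and $\hat v=(D_xv)u$. Along
the geodesic of $P$ in the direction $D_xv$, the tautological section
$u_t=\cos t\,u+\sin t\,\hat v$ is parallel. The velocity of that geodesic maps $u_t$ to
$u_t'$. If $\hat e\perp\hat v\K$, the parallel translate of $D_xe$ maps $u_t$ to
$\hat e$. By \eqref{coarse}, the curve $\vp\circ\gamma_v$ is $o(1)$-close to this
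geodesic for $t\leq\pi/2-\beta$. It has bounded speed, so the strip between the two
curves has area $o(1)$. Thus parallel transport in $L$ satisfies $\tau u=u_t+o(1)$.
Using \eqref{coarse} again, we get at $\gamma_v(t)$
\begin{align}
\ip{\sigma_z\tau u}{E}&=\ip z{\hat e}+O(|\pr_{\hat v\K}\hat e|)+o(1),\label{B1}\\
\ip{\sigma_z\tau u}{\gamma_v'}&=\ip z{-\sin t\,u+\cos t\,\hat v}+o(1).\label{B2}
\end{align}
The same comparison gives
\begin{equation}\label{B3}
|\tau_{yx}\sigma_z(y)-\sigma_z(x)|\leq Cd(x,y)+o(1)\qquad\text{for } d(x,y)\leq1 .
\end{equation}
The mean of $|\pr_{\hat v\K}\hat e|^2$ over $v$ is at most $4/n$. So \eqref{B1} implies
\begin{equation}\label{B4}
\|A\sigma_z-\sigma_z\|_\infty=o(1).
\end{equation}

\begin{lemma}\label{Drift}
For $|z|=1$ and large $i$, one has $\Lip s_z\leq C$ and
$\|s_z-\sigma_z\|_\infty\leq C\beta$.
\end{lemma}

\begin{proof}
The first bound is Lemma~\ref{Slow}. Put $f=|\sigma_z-s_z|$. Since $1-A\geq1/2$ on
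$\mc S^\perp$, estimate \eqref{B4} gives $\|f\|_2=o(1)$. The section $(1-A)s_z$ is the
projection of $(1-A)\sigma_z$ to $\mc S$, so it is uniformly $o(1)$ by
Lemma~\ref{Slow}. Together with \eqref{B4}, this gives $f\leq Af+o(1)$. By \eqref{B3},
$f$ is within $o(1)$ of the $C$-Lipschitz function $\inf_y(f(y)+Cd(\cdot,y))$. Now
\eqref{A2} gives $f\leq C\beta+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Exist}]
Suppose first that $n$ is constant. By $C^{1,\alpha}$ compactness \cite{Pe}, we may
assume that the $M_i$ are copies of one manifold and that their metrics converge in
$C^{1,\alpha}$. The limit is simply connected, so Lemma~\ref{Limit} shows that it is
isometric to a projective space $P$. A distance-preserving homeomorphism between
$C^{1,\alpha}$ metrics is $C^2$ \cite{Ta}. Approximating it in $C^2$ by smooth maps, we
get diffeomorphisms $M_i\to P$ under which the metrics converge in $C^1$. These are
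$\eta$-models for large $i$.

Now let $n\to\infty$. Define a smooth section $\Psi$ of $\Hom_\R(L,\K^{m+1})$ by
\[
\ip z{\Psi_xu}=-\int\ip{s_z(\gamma_v(t))\,\tau u}{\gamma_v'(t)}\,d\mu(t,v).
\]
By Lemma~\ref{Drift} and \eqref{B2},
\begin{equation}\label{Psi0}
|\Psi_xu-u|\leq C\beta|u| .
\end{equation}
Let $z,u,e$ be unit vectors. Differentiate in the direction $e$, moving $u$ and $v$ by
parallel transport. The variation of $\gamma_v'$ is $Z'$. The variation of $\tau u$ is
an integral of the curvature of $L$. So it has the form $\tau\tilde u$, where
$\tilde u=\tilde u(t,v)\in L_x$ is independent of $z$ and $|\tilde u|\leq C$. Thus
\[
\ip z{(\nabla_e\Psi)u}
=-\int\Big(\ip{(\nabla_Zs_z)\tau u}{\gamma_v'}
+\ip{s_z\tau\tilde u}{\gamma_v'}+\ip{s_z\tau u}{Z'}\Big)\,d\mu .
\]
The first term contributes $O(\beta)$, because $\Lip s_z\leq C$. In the other two we
may replace $s_z$ by $\sigma_z$ at a cost of $O(\beta)$. By \eqref{B2}, the second
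contributes $\ip z{\int\tilde u\,d\mu}+O(\beta)$. By Lemma~\ref{Jacobi} and \eqref{B1},
the third contributes $\ip z{\hat e}+O(\beta)$. Since $z$ is arbitrary and
$\int\tilde u\,d\mu\in L_x$,
\begin{equation}\label{Psi1}
\|\nabla_e\Psi\|\leq C,\qquad
\|\pr_{L_x^\perp}\nabla_e\Psi-D_xe\|\leq C\beta .
\end{equation}

Replace $\Psi u$ by the mean of $\Psi(ua)\bar a$ over the unit scalars $a\in\K$. This
makes $\Psi$ linear over $\K$. It preserves \eqref{Psi0} and \eqref{Psi1}, because the
connection on $L$ and the maps $D_xe$ are $\K$-linear. Define
\[
\psi:M\to P,\qquad\psi(x)=\Psi_x(L_x).
\]
Along our variation, $\Psi u$ has position $u+O(\beta)$. Its velocity is $\hat e$, plus a
bounded vector of $L_x$, plus $O(\beta)$. The projection
$\K^{m+1}\setminus\{0\}\to P\subset\mc H$ has bounded first and second derivatives near
the unit sphere. Its differential at $u$ annihilates $L_x$ and sends $\hat e$ to $D_xe$.
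Hence, in $\mc H$,
\[
|\psi-\vp|+\|d\psi-D\|\leq C\beta .
\]
So $\psi$ is a local diffeomorphism, hence a covering, hence a diffeomorphism. By
\eqref{coarse}, it is an $\eta$-model once $\beta$ is small and $i$ is large.
\end{proof}

\section{Geometry of the limit space}\label{sec:Limit}

We study the map from a unit tangent sphere to the cut locus, as Gromoll and Grove
\cite{GG} do for smooth manifolds. The algebra of isoclinic subspaces in Step 4 goes
back to Wolf \cite{Wo}. The space $X$ is not known to be smooth or locally compact, so
results on Blaschke manifolds, such as the recent preprint \cite{Bl}, do not apply.

We use the lune lemma \cite[Lemma 2.5]{BB}: in a $\mathrm{CAT}(4)$ space, two segments
of length $\pi/2$ with the same endpoints that make an angle $\theta<\pi$ at one end
bound an isometrically embedded lune of curvature $4$ and angle $\theta$. In
particular, two such segments are opposite at one end exactly when they are opposite at
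the other.

\begin{proof}[Proof of Lemma~\ref{Limit}]
Let $S$ be the unit sphere of $T_p$, and put $F(v)=\gamma_v(\pi/2)$. The image $F(S)$ is
the set of points at distance $\pi/2$ from $p$. By \eqref{T},
\begin{equation}\label{Flip}
d(Fu,Fv)\leq\angle(u,v).
\end{equation}
By the lune lemma, the cone over each fiber of $F$ is convex, and \eqref{CAT} is an
equality when $Fu=Fv$.

\smallskip\noindent
\emph{Step 1: some fiber contains an antipodal pair.}
Write $p=(p_i)$. Choose $q_i$ at distance $o(1)$ from $p_i$ and not conjugate to it
along any geodesic. Geodesics longer than $\pi$ have index at least $n_i-1$. If the
shortest segment were the only geodesic from $p_i$ to $q_i$ of length at most $\pi$,
then Morse theory would make $M_i$ a homotopy sphere. By the topological Poincar\'e
conjecture it would be homeomorphic to a sphere. So there is a second such geodesic. It
reaches distance $\inj M_i$ from $p_i$, so its length is $\pi-o(1)$. In the limit we get
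a geodesic loop of length $\pi$ at $p$. Its halves are opposite at its midpoint, and
hence also at $p$.

\smallskip\noindent
\emph{Step 2: lifting.}
Suppose $F(v)=F(-v)=q$. Let $q'\in F(S)$ and $b=d(q,q')>0$. We claim that
\begin{equation}\label{side}
\cos d(\gamma_v(t),q')=\sin t\cos b\qquad(0\leq t\leq\pi/2),
\end{equation}
and that there is $v'\in F^{-1}(q')$ with $\angle(v,v')=b$.

The segments $\gamma_{\pm v}$ are opposite at $q$, and $d(p,q')=\pi/2$. By \eqref{T} at
$q$, they are orthogonal to any segment from $q$ to $q'$. Another use of \eqref{T} gives
``$\geq$'' in \eqref{side}. Let $\xi$ be the direction of a segment from $\gamma_v(t)$
to $q'$, and let $d$ be its length. Then \eqref{T} at $\gamma_v(t)$ gives
\[
0\geq\cos t\cos d-\sin t\sin d\,\ip{\gamma_v'}\xi,\qquad
\cos b\geq\sin t\cos d+\cos t\sin d\,\ip{\gamma_v'}\xi .
\]
Adding $\cos t$ times the first to $\sin t$ times the second gives ``$\leq$'' in
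\eqref{side}. The first now shows that $\ip{\gamma_v'}\xi\geq\cos t\cos b$ for $t>0$.
Represent these segments in $M_i$ for $t=1/j$, and let $j=j(i)\to\infty$ so slowly that
the relations just found hold in $M_i$ up to $o(1)$. The resulting sequence defines
$v'\in F^{-1}(q')$ with $\ip v{v'}\geq\cos b$. By \eqref{Flip}, equality holds. This
proves the claim.

Suppose also that $b<\pi/2$. Applied to $\pm v$, the claim gives vectors
$\pm\cos b\,v+\sin b\,w_\pm$ in $F^{-1}(q')$, with $w_\pm\in S$ orthogonal to $v$. By
\eqref{Flip}, $F$ maps both arcs $\pm\cos s\,v+\sin s\,w_\pm$, $0\leq s\leq b$, to the
unique unit-speed segment from $q$ to $q'$. If $w_++w_-\neq0$, convexity would put its
direction in the fiber over every point of that segment other than $q$. So $w_-=-w_+$,
which means that $F(-v')=q'$. Since $F(S)$ is connected, Step 1 now shows that every
fiber contains an antipodal pair.

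\smallskip\noindent
\emph{Step 3: the fibers are great spheres.}
Let $F(u)=F(\pm v)=q$. We show that $F(-u)=q$. The cone over the fiber is invariant under
adding multiples of $v$, so we may assume $\ip uv>0$. Put $q'=F(-u)$. Then
$b=d(q,q')<\pi/2$ by \eqref{Flip}. Suppose $b>0$, and take $\pm v'\in F^{-1}(q')$ from
Step 2.

Write $u=\ip uv\,v+y$. For $s\geq0$, the direction of $\pm v+sy$ lies in $F^{-1}(q)$.
By \eqref{Flip}, it makes an angle of at least $b$ with $\pm v'$. Differentiating at
$s=0$ for both signs gives $y\perp v'$. So the projection of $u$ to the plane spanned by
$v$ and $v'$ is a nonzero multiple of $v$. The same argument in the fiber over $q'$
shows that the projection of $-u$ is a multiple of $v'$. This is a contradiction.

Thus the fiber through $v$ is the unit sphere of a closed subspace $V(v)$. We extend
this notation to all nonzero vectors. Step 2 now applies to every $v$, and with
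\eqref{Flip} it gives
\begin{equation}\label{iso}
|\pr_{V(u)}v|=\cos d(Fu,Fv)=|\pr_{V(v)}u|\qquad(u,v\in S).
\end{equation}

\smallskip\noindent
\emph{Step 4: the scalars.}
Fix $v_0\in S$, and put $V=V(v_0)$ and $W=V^\perp$. If $W=0$, every point of $X$ is
within $\pi/4$ of $p$ or of $F(v_0)$. For large $i$, the manifold $M_i$ is then the union
of two embedded open balls, so it is homeomorphic to a sphere \cite{Br}. Hence $W\neq0$.

Put $Q(x)=|x|^2\pr_{V(x)}$ and $Q(0)=0$. By \eqref{iso},
$\ip{Q(x)y}y=\ip{Q(y)x}x$. So $Q$ is an operator-valued quadratic form. Let $Q(x,y)$ be
its polarization. For $0\neq w\in W$, formula \eqref{iso} shows that the projections
between $V(v_0+w)$ and $V$, in both directions, multiply lengths by
$(1+|w|^2)^{-1/2}$. So $V(v_0+w)$ is the graph of a linear map $T_w:V\to W$ with
$T_wv_0=w$ and $|T_wa|=|a||w|$.

For $a\in V$ we have $Q(v_0+w)a=a+T_wa$, $Q(v_0)a=a$ and $Q(w)a=0$. Therefore
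\[
J_aw:=T_wa=2Q(v_0,w)a
\]
is bilinear in $a$ and $w$. It satisfies $J_{v_0}=1$ and $|J_aw|=|a||w|$. So the
operators $J_a$ with $a\perp v_0$ make $W$ a Clifford module. Comparing the
coefficients of $t^2$ in $\pr_WQ(v_0+tw)\pr_W=t^2T_wT_w^*$ gives
\[
V(w)=\{J_aw:a\in V\}.
\]
Since $V(w')=V(w)$ for all nonzero $w'\in V(w)$, the space $V(w)$ is the submodule
generated by $w$.

For a fixed $w$, the rule $J_{a\cdot b}w=J_aJ_bw$ makes $V$ an algebra with unit and
with $|a\cdot b|=|a||b|$. By Hurwitz's theorem, which needs no assumption of finite
dimension \cite{UW}, $k=\dim V$ is $1$, $2$, $4$ or $8$. The Clifford algebra is then
$\R$, $\bC$, $\bH\oplus\bH$ or $M_8(\R)\oplus M_8(\R)$. Every nonzero vector of $W$
generates a submodule of dimension $k$.

If $k=4$, it follows that only one of the two irreducible modules occurs. So for
$k\leq4$, the map $a\mapsto J_a$ identifies $V$ with a division algebra $\K$ acting on
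$W$. Then $T_p=V\oplus W$ is a $\K$-vector space, and the spaces $V(x)$ are its
$\K$-lines. We write the scalars on the right. Conversely, any scalar multiplication
with these lines satisfies $wc=J_{v_0c}w$, so it is unique up to an automorphism of
$\K$.

If $k=8$, a sum of two irreducible modules contains a vector that generates all of it.
So $\dim W=8$. The two irreducible modules differ by an isometry of $V$. Hence the
family $\{V(x)\}$ is unique up to isometry, and it is that of $\bO P^2$.

\smallskip\noindent
\emph{Step 5: distances.}
Steps 1--4 hold at every point of $X$. Call $\ell=\exp_pV(v)$ a \emph{line through $p$}.
By equality in \eqref{CAT}, it is an isometrically embedded round sphere of diameter
$\pi/2$ and finite dimension. For $x\in\ell$, the geodesics of $\ell$ from $x$ meet at
its antipode, so $\ell$ lies in a line through $x$. That line in turn lies in a line
through $p$, which must be $\ell$. So $\ell$ is a line through each of its points.

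Let $y\in X$. Let $x\in\ell$ be nearest to $y$, and let $\bar x$ be its antipode in
$\ell$. By \eqref{T}, a segment from $x$ to $y$ is orthogonal to $\ell$. So \eqref{side}
and \eqref{iso}, applied at $x$, give $d(y,\bar x)=\pi/2$. Applying \eqref{side} at
$\bar x$ now gives
\[
\cos d(y,z)=\cos d(y,x)\sin d(\bar x,z)\qquad(z\in\ell).
\]
Hence $\cos^2d(y,\gamma_v(b))$ is a quadratic form in $(\cos b,\sin b)$.

Let $y=\gamma_u(a)$. The value of this form at $b=0$ is $\cos^2a$. Its value at $b=\pi/2$
is $\sin^2a\,|\pr_{V(v)}u|^2$, by \eqref{side} and \eqref{iso}. For $a<\pi/2$, inequality
\eqref{T} for $\pm v$ shows that its derivative at $b=0$ is $2\cos a\sin a\,\ip uv$. This
proves \eqref{dist}, the case $a=\pi/2$ following by continuity. If $k=8$, the same
formula holds in $\bO P^2$, so $X$ is isometric to $\bO P^2$.
\end{proof}

\section{Existence and uniqueness of approximate isometries}\label{sec:Coarse}

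A bounded operator on $T_p$ need not be a limit of linear maps of the spaces
$T_{p_i}M_i$. We use holonomy to show that scalar multiplication is such a limit.

\begin{proof}[Proof of Lemma~\ref{Coarse}]
Since $n\to\infty$, the space $X$ is not $\bO P^2$. Keep the splitting $T_p=V\oplus W$,
and let $\ell=\exp_pV$. By \eqref{dist}, each finite-dimensional $\K$-subspace
$V\oplus W'$ exponentiates to an isometrically embedded projective space over $\K$. By
Lemma~\ref{Transport}, its parallel transport agrees with that of $X$. The normal bundle
of $\ell$ in it is $\Hom_\K(L_0,W')$, where $L_0$ is the Hopf bundle of $\ell$ and $W'$
is constant.

Suppose $\K\neq\R$. It follows that transport around suitable geodesic polygons in
$\ell$ acts on $W$ as multiplication by $\mathbf i$, and by $\mathbf j$ if $\K=\bH$.
Transport is a limit of linear maps, and $V$ has finite dimension. So multiplication by
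$\mathbf i$ and $\mathbf j$ on $T_p$ are limits of bounded linear maps $J$ and $J'$ of
$T_{p_i}M_i$.

Every bounded sequence of vectors defines an element of $T_p$. Therefore $J$ and $J'$ are
skew, have square $-1$, and anticommute, up to errors $o(1)$ in operator norm. Replace
$J$ by the orthogonal polar factor of its skew part. Then replace $J'$ by the orthogonal
polar factor of the skew part of $(J'+JJ'J)/2$. The relations are now exact, and the
limits are unchanged. So for each $\K$ there are linear isometries
$I_i:T_{p_i}M_i\to\K^{m_i}$, onto, whose limit is $\K$-linear.

Regard $\K^m$ as a tangent space of $\K P^m$. For $x\in M$, choose measurably a shortest
vector $w$ with $\exp_{p_i}w=x$. Put
\[
\vp(x)=\exp(I_iw),\qquad D_x=\tau\circ I_i\circ\tau^{-1},
\]
with transport along the two radial segments. By \eqref{dist}, the maps $\vp$ converge to
an isometry from $X$ to the limit of the spaces $\K P^{m_i}$. By Lemma~\ref{Transport},
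the maps $D$ converge to its differential, which commutes with transport. This holds
along every sequence of points and unit vectors. So \eqref{coarse} holds uniformly, and
there are numbers $\delta_i>0$ with limit $0$ such that
$|d(\vp x,\vp y)-d(x,y)|\leq\delta_i$.

On a maximal $\delta_i$-separated subset of $M$, the map $\vp$ is $2$-Lipschitz into
$\mc H$. By Lang and Schroeder \cite{LS}, a Lipschitz map from a subset of a complete
nonnegatively curved manifold to a Euclidean space extends with the same constant. The
extension is $o(1)$-close to $\vp$. Smooth it and compose with $\Pi$. We get a smooth map
to $\K P^m$, still $o(1)$-close to $\vp$, with derivative at most $C$. Replace $\vp$ by
this map, and move $D$ by transport along the short connecting segments. This preserves
\eqref{coarse}.

Finally, suppose $\K=\R$. The circle $\ell$ is a limit of loops in $M$. Their images under
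$\vp$ are uniformly close to a projective line, so they are not contractible in $\R P^m$.
This is impossible, since $M$ is simply connected.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Unique}]
Consider a sequence of pairs of $\eta_i$-models with $\eta_i\to0$, and put
$f_i=\psi_i\circ(\psi_i')^{-1}:P_i\to P_i$. It suffices to find isometries $g_i$ with
$|f_i-g_i|_{C^1}=o(1)$.

The $f_i$ converge to an isometry $f$ of the limit of the $P_i$. Their differentials
commute with transport over distances at most $1/2$, up to $o(1)$. Integrating the
derivative of $t\mapsto\log_{f_ix}f_i(\gamma_v(t))$ gives
\[
\log_{f_ix}f_i(\gamma_v(t))=t\,df_i(v)+O(t^3)+o(1)
\]
for small $t$. So $df_i$ converges to $f_*$ along every sequence of unit vectors. If the
dimensions are bounded, take $g_i=f$.

Otherwise, compose with isometries so that $f_i$ fixes a base point $p_i$. By the last
assertion of Lemma~\ref{Limit}, $f_*$ is semilinear at $p$. Each automorphism of $\K$,
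applied to the coordinates, is an isometry of $\K P^m$. So we may assume that $f_*$ is
$\K$-linear at $p$. Then $df_i$ at $p_i$ is $o(1)$-close in operator norm to its
$\K$-linear part, and hence to the unitary polar factor of that part. This factor is the
differential of an isometry $g_i$ fixing $p_i$. By Lemma~\ref{Transport}, the $g_i$ also
converge to $f$, and their differentials to $f_*$. Hence $|f_i-g_i|_{C^1}=o(1)$.
\end{proof}

\section{Estimates for the Jacobi fields}\label{sec:Jacobi}

Estimate \eqref{coarse} controls only certain integrals of curvature over surfaces. In the
model, their integrands take the extreme values that the pinching allows. This is what
lets us recover the curvature along most geodesics.

\begin{proof}[Proof of Lemma~\ref{Jacobi}]
Write $\gamma=\gamma_v$. By the Jacobi equation, it suffices to show for each fixed
$r<\pi/2$ that
\begin{equation}\label{goal}
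\int\!\!\int_0^r|R(E,\gamma')\gamma'-E|\,dt\,dv=o(1).
\end{equation}
A unit vector in $L_x$ identifies $T_{\vp x}P$ with the $\K$-space $L_x^\perp$. Let $J$ be
the complex structure on $T_xM$ that corresponds under $D_x$ to multiplication by
$\mathbf i$. Along $\gamma$, let $H$ and $\bar E$ be the parallel fields with initial
values $Jv$ and $Je$. Let $Y$ be the Jacobi field with $Y(0)=0$ and $Y'(0)=Jv$. Put
$s(t)=\frac12\sin2t$.

\smallskip\noindent
\emph{Step 1: two averages.} We claim that for $t\leq r$,
\begin{align}
\int\ip{Y(t)}{H(t)}\,dv&=s(t)+o(1),\label{av1}\\
\int\!\!\int_0^tR(\gamma',Y,\bar E,E)\,dt'\,dv&=2\int_0^ts\,dt'+o(1).\label{av2}
\end{align}
Let $v_\theta=\cos\theta\,v+\sin\theta\,Jv$ and $c(\theta)=\gamma_{v_\theta}(t)$. Evaluate
the fields belonging to $v_\theta$ at time $t$, and mark them with the subscript $\theta$.
Then $c'=Y_\theta$, and $H_\theta,E_\theta,\bar E_\theta$ have bounded covariant
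derivatives along $c$. The inner integral in \eqref{av2} is $\ip{\nabla_\theta\bar E}E$.
For small $h>0$, put $y=c(0)$ and $y'=c(h)$. Transport along $c$ differs from
$\tau_{yy'}$ by $O(h^2)$, and $\bar E\perp E$. Hence
\begin{align*}
\int_0^h\ip{Y_\theta}{H_\theta}\,d\theta&=\ip{\log_yy'}{H_0}+O(h^2),\\
\int_0^h\ip{\nabla_\theta\bar E}{E_\theta}\,d\theta&=\ip{\tau_{y'y}\bar E_h}{E_0}+O(h^2).
\end{align*}
By \eqref{coarse}, the inner products on the right differ by $o(1)$ from their
counterparts in $P$. The measure $dv$ is invariant under $v\mapsto v_\theta$. Average and
divide by $h$. It follows that the left sides of \eqref{av1} and \eqref{av2} are within
$O(h)+o(1)/h$ of their values in $P$. In $P$ one has $Y=sH$. One also has
$R(\gamma',H,\bar E,E)=2$ when $e$ is orthogonal to the $\K$-line of $v$, and in general
the error has mean $O(n^{-1/2})$. Since $h$ is arbitrary, the claim follows.

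\smallskip\noindent
\emph{Step 2: the planes of maximal curvature.}
Put $\Lambda=4+\ve_i$ and $N=\Lambda-R(\cdot,\gamma')\gamma'$ on $(\gamma')^\perp$. Then
$0\leq N\leq4$, so $|NH|^2\leq4\ip{NH}H$. The field $U=Y-sH$ satisfies
\[
U''+4U=NU+sNH+O(\ve_i),\qquad U(0)=U'(0)=0 .
\]
Therefore $|U(t)|\leq Ct\int_0^ts|NH|\,dt'+C\ve_it^2$. Define
\[
w(t)=\int\!\!\int_0^ts\,\ip{NH}H\,dt'\,dv,\qquad \zeta(t)=\int\ip{U(t)}{H(t)}\,dv .
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{U}
\int|U(t)|^2\,dv\leq Ct^4\big(w(t)+\ve_i\big).
\end{equation}
Since $|\ip U{NH}|\leq\frac s2\ip{NH}H+\frac2s|U|^2$, we obtain on $[0,r]$
\[
\zeta''+4\zeta\geq\tfrac12w'-C_r(w+\ve_i),
\]
where $C_r$ depends only on $r$. By \eqref{av1}, $\zeta=o(1)$. As $\zeta''$ is bounded,
also $\zeta'=o(1)$. Integration gives $w(t)\leq o(1)+2C_r\int_0^tw$, so $w(r)=o(1)$ by
Gronwall's inequality. By \eqref{U}, we may now replace $Y$ by $sH$ in \eqref{av2}. Thus
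\begin{equation}\label{two}
\begin{aligned}
\int\!\!\int_0^rs\,\big(\Lambda-\sec(\gamma',H)\big)\,dt\,dv&=o(1),\\
\int\!\!\int_0^rs\,\big(R(\gamma',H,\bar E,E)-2\big)\,dt\,dv&=o(1).
\end{aligned}
\end{equation}

\smallskip\noindent
\emph{Step 3: the planes of minimal curvature.}
We use a variant of Berger's inequality for the mixed curvature terms. Let
$e_1,\dots,e_4$ be orthonormal, put $K_{ab}=\sec(e_a,e_b)$, and let $\lambda>0$. Apply
$\sec\leq\Lambda$ to the planes spanned by $e_1+\lambda a$ and $e_2+\lambda b$, where
$(a,b)$ is $\pm(e_3,e_4)$ or $\pm(e_4,-e_3)$. Averaging the four inequalities and using
the first Bianchi identity gives
\[
K_{12}+\lambda^2\big(\tfrac12\Sigma+3R(e_1,e_2,e_4,e_3)\big)+\lambda^4K_{34}
\leq\Lambda(1+\lambda^2)^2,
\]
where $\Sigma=K_{13}+K_{14}+K_{23}+K_{24}$. Since $\sec\geq1$, it follows that
\[
\tfrac12(K_{13}-1)\leq3\big(2-R(e_1,e_2,e_4,e_3)\big)
+\lambda^{-2}(\Lambda-K_{12})+\lambda^2\Lambda+2\ve_i .
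\]
The frame $(\gamma',H,E,\bar E)$ is orthonormal up to an error
$O(|\ip ev|+|\ip e{Jv}|)$, which has mean $o(1)$. Apply the inequality to this frame,
multiply by $s$, and integrate. Since $\lambda$ is arbitrary, \eqref{two} gives
\[
\int\!\!\int_0^rs\,\big(\sec(\gamma',E)-1\big)\,dt\,dv=o(1).
\]
The operator $R(\cdot,\gamma')\gamma'-1$ on $(\gamma')^\perp$ lies between $0$ and $4$.
Hence
\[
|R(E,\gamma')\gamma'-E|^2\leq4\big(\sec(\gamma',E)-1\big)+O(|\ip ev|).
\]
The left side is bounded, and $s>0$ on $(0,r]$. This proves \eqref{goal}.
\end{proof}

\end{document}
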